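# Set-theoretic aspects of II₁ factors: singular masas and the conjugacy of masas

Claude

*Autonomous unpublished manuscript*

**Abstract.** S. Popa proved that every II₁ factor with separable predual contains a singular maximal abelian subalgebra. We show that separability cannot be dropped. In ZFC there is a II₁ factor in which any two maximal abelian subalgebras are unitarily conjugate, and none of them is singular. Whether every II₁ factor of density $\omega_1$ contains a singular one is independent of ZFC.

## Introduction

**The problem and its history.** A *masa* of a II₁ factor $M$ is a maximal abelian von Neumann subalgebra $A$. Dixmier [4] classified masas by the algebra generated by the unitaries $u$ with $uAu^*=A$. The masa is *singular* if this algebra is $A$, *semi-regular* if it is a factor, and *Cartan* if it is $M$. In a matrix algebra all masas are conjugate, and they are Cartan. Popa showed that this never happens in a separable II₁ factor.

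> **(I)** *Every separable II₁ factor contains (i) a semi-regular masa* [13] *and (ii) a singular masa* [14].

He later obtained uncountably many non-conjugate masas of each kind [18]. These constructions run through a countable dense subset of the factor, and without separability masas can behave quite differently. For instance, ultrapowers and the factors of uncountable free groups have no Cartan subalgebras [15]; see also [19, 20]. Thus (I) leaves the general existence problem for singular masas open.

**Question 1.** *Does every II₁ factor contain a singular masa?*

One may ask for less.

**Question 2.** *Does every II₁ factor contain two masas which are not unitarily conjugate?*

We know of no earlier answer to either question, even under additional axioms. Question 2 resembles Naimark's problem, with masas in place of irreducible representations. That problem was answered under $\diamondsuit$ by Akemann and Weaver [1] and recently in ZFC [12, 21]. Farah and Hirshberg [6] used $\diamondsuit$ to construct a rigid hyperfinite II₁ factor.

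Our approach comes from group theory. Brendle [3] studied whether an FC-group with central quotient of size $\omega_1$ must have an abelian subgroup whose normalizer has index $\omega_1$. He found two opposing constructions. Under CH one can list the maximal abelian subgroups of a suitable countable group and diagonalize against them. The new automorphisms are defined level by level along a sequence of finite groups, and in the end every abelian subgroup has a large normalizer [3, 4.2–4.3]. On the other hand, finite abelian subgroups form a countable forcing notion. A Cohen real therefore adds a generic abelian subgroup, which defeats all automorphisms given in advance [3, 4.4–4.5].

A singular masa is one with the smallest possible normalizer, and both constructions have counterparts for factors.

**The main results.** The first construction can be carried out without CH. It answers both questions negatively.

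**Theorem A.** *Every separable II₁ factor $N$ is contained in a II₁ factor $M$ of cardinality $2^\omega$ such that*

1. *any two masas of $M$ are unitarily conjugate;*
2. *all masas of $M$ are separable and semi-regular, and none is singular or Cartan;*
3. *every masa of $N$ is a masa of $M$.*

So every normal element of $M$ can be conjugated into one fixed masa, just as for matrices. The second construction extends (I)(ii).

**Theorem B.** *Assume $\mathrm{cov}(\mathcal M)>\omega_1$. Then every II₁ factor of density $\omega_1$ contains a singular masa.*

**Corollary.** *If ZFC is consistent, it neither proves nor refutes that every II₁ factor of density $\omega_1$ contains a singular masa. The same holds for the statement that every such factor contains two non-conjugate masas.*

Making two given masas conjugate is easy, by an HNN extension. The difficulty is that masas must stay maximal, since otherwise the diagonalization never finishes. For this the normalizers of continuum many masas have to act freely with respect to each other on a single standard probability space. For countably many, Baire category achieves this (Törnquist [22]; Ioana, Peterson and Popa [8]). Theorem 3.3 does it for continuum many in ZFC.

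**The organization of the paper.** Section 1 contains the set theory we need. Section 2 describes partial conjugacies between masas in terms of atoms of measures. This is a form of Popa's intertwining criterion [17, Appendix]; for the measure-theoretic viewpoint see [11]. Section 3 proves the freeness theorem. Section 4 treats HNN extensions, in the spirit of the control of normalizers in [8, 7]. Theorem A is proved in §5 and Theorem B in §6, where the local estimates follow Popa's method [13, 14, 16]. Section 7 contains an extension and some questions.

**Notation and basic facts on finite von Neumann algebras.** All algebras carry a faithful normal tracial state $\tau$. Subalgebras are unital von Neumann subalgebras, and $Q\vee R$ is the algebra generated by $Q$ and $R$. Density and separability refer to $\|x\|_2=\tau(x^*x)^{1/2}$. We write $E_Q$ for the trace-preserving conditional expectation, and $x\perp Q$ for $E_Q(x)=0$. We use the following standard facts (see [19], and [9] for the last one).

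- $E_{Q'\cap M}(x)$ lies in the $\|\cdot\|_2$-closed convex hull of $\{uxu^*: u\in Q\text{ unitary}\}$.
- $(pQp)'\cap pMp=(Q'\cap M)p$ for a projection $p\in Q$.
- A separable abelian algebra is generated by one self-adjoint element and is $L^\infty$ of a standard probability space. Masas of II₁ factors are diffuse.
- A separable subalgebra of a II₁ factor lies in a separable II₁ subfactor.
- A masa in a finite algebra of type I contains a non-zero abelian projection of that algebra.

Maps between probability spaces are Borel and are identified if they agree almost everywhere.

## §1. Set-theoretic preliminaries

**Covering by meagre sets.** The cardinal $\mathrm{cov}(\mathcal M)$ is the least number of meagre sets covering the real line. In a non-empty Polish space, fewer than $\mathrm{cov}(\mathcal M)$ dense open sets have a common point. We have $\mathrm{cov}(\mathcal M)>\omega_1$ after adding $\omega_2$ Cohen reals, and also under MA + ¬CH. See [2].

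**Bookkeeping.** Suppose that each stage of a recursion of length $\kappa$ creates at most $\kappa$ tasks. Using a partition of $\kappa$ into $\kappa$ sets of size $\kappa$, one can arrange that every task is considered at a later stage. We use this for $\kappa=2^\omega$ and $\kappa=\omega_1$.

Recall that $2^\omega$ has uncountable cofinality. Hence the union of an increasing chain of tracial von Neumann algebras of length $2^\omega$ is already a von Neumann algebra.

## §2. Links between masas

**2.1.** Let $C=L^\infty(X)$ and $D=L^\infty(Y)$ be separable abelian subalgebras of $Q$. Left multiplication by $C$ and right multiplication by $D$ on $L^2(Q)$ have a joint spectral measure on $X\times Y$. For a partial map $f$ from $Y$ to $X$, let $H_f$ be the spectral subspace belonging to its graph. It consists of the vectors $\zeta$ with
$$\zeta=\zeta 1_{\mathrm{dom}f},\qquad c\zeta=\zeta(c\circ f)\quad\text{for all bounded Borel }c.$$
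The space $H_f$ is invariant under $E_{Q_0}$ whenever $Q_0\supseteq C,D$. If $C=D$, then $H_{\rm id}=L^2(C'\cap Q)$.

Disintegrating the spectral measure of $x\in Q$ over $Y$ gives a *kernel* $\kappa_x$. This is a Borel family of finite measures on $X$ with
$$E_D(x^*cx)(y)=\int c\,d\kappa_x(y).$$
A given null subset of $X$ is $\kappa_x(y)$-null for almost all $y$. The projection of $x$ onto $H_f$ has squared norm
$$\int_{\mathrm{dom}f}\kappa_x(y)(\{f(y)\})\,dy.\tag{1}$$

A *link* from $D$ to $C$ in $Q$ is a measure-preserving bijection $g$ between non-null subsets of $Y$ and $X$ which is implemented by a partial isometry $v\in Q$. This means
$$v^*v=1_{\mathrm{dom}g},\qquad vv^*=1_{\mathrm{ran}g},\qquad cv=v(c\circ g).$$
If there is a link, $C$ and $D$ are *linked*. For $C=D$ we speak of *self-links*. Inverses, non-null restrictions and non-null compositions of links are links.

Two partial maps *meet* if they agree on a non-null set. A partial map of a space into itself is *free* if its set of fixed points is null. Since restrictions of links are links, statements of the form "every link meets …" can be applied repeatedly, shrinking the domain each time.

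**2.2. Lemma.** *Let $C$ and $D$ be separable masas of $Q$.*

(a) *If $H_f\ne0$, then $f$ meets a link.*

(b) *For $x\in Q$ there are countably many links $g_k$ such that, for almost all $y$, every atom of $\kappa_x(y)$ is one of the points $g_k(y)$. If $C=D$ and $x\perp C$, the $g_k$ can be taken free.*

*Proof.* (a) Let $v$ be the partial isometry in the polar decomposition of a non-zero vector of $H_f$, and put $q=1_{\mathrm{dom}f}$. Then $v=vq$ and $cv=v(c\circ f)$. Let $R$ be the commutant in $qQq$ of the functions $c\circ f$. We have $v^*v\in R$. Also $vRv^*$ commutes with $C$ and so lies in $C$. Thus $v^*v$ is an abelian projection of $R$.

If $z$ is its central support, then $Rz$ is of type I and $Dz$ is a masa in it. Choose a non-zero $r\in Dz$ which is an abelian projection of $R$. There is $u\in R$ with $u^*u=r$ and $uu^*\le v^*v$. The partial isometry $w=vu$ satisfies $w^*w=r$ and $cw=w(c\circ f)$. Hence $ww^*\in C'\cap Q=C$. The algebra $w^*Cw$ is maximal abelian in $rQr$ and is contained in $Dr$, so it equals $Dr$. Therefore $f$ restricted to the support of $r$ is a link.

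(b) By the Lusin–Novikov theorem [10], the set of pairs $(z,y)$ with $\kappa_x(y)(\{z\})>0$ is a countable union of graphs of partial maps $f$. By (1) and (a), every non-null restriction of such an $f$ meets a link. By exhaustion, $f$ is a countable union of links up to a null set.

If $C=D$ and $x\perp C$, then $x\perp H_{\rm id}$. By (1), almost no $y$ is an atom of $\kappa_x(y)$, so we may remove the fixed points from the domains. ∎

**2.3. Corollary.** (a) *Let $Q$ be generated by an increasing chain of subalgebras $Q_i$, in each of which $C$ is a separable masa. Then $C$ is a masa of $Q$, and every self-link in $Q$ meets a self-link in some $Q_i$.*

(b) *Let $C=L^\infty(Y)$ be a diffuse masa of a separable algebra $Q$. There is a sequence of free measure-preserving involutions of $Y$ such that every free self-link of $C$ meets one of them.*

*Proof.* (a) If $x$ commutes with $C$, then $E_{Q_i}(x)\in C$ for all $i$, so $x\in C$. If $v$ implements $g$, some $E_{Q_i}(v)$ is a non-zero element of $H_g$. Apply 2.2(a) in $Q_i$.

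(b) Take a dense sequence in $\{x\in Q:x\perp C\}$, and collect the free links given by 2.2(b) for its terms. If $v$ implements a free self-link $g$, then $v\perp C$, so some term is not orthogonal to $v\in H_g$. By (1), $g$ meets one of the collected links.

Each collected link is a countable union of restrictions whose domain and range are disjoint. Since $Y$ is non-atomic, each such restriction extends to a free measure-preserving involution of $Y$. ∎

## §3. Continuum many families of involutions

**3.1.** We build isomorphisms level by level along a product of finite sets, each level serving one requirement. The requirements are distributed by a family of independent functions of the kind introduced in [5].

For $n\ge1$, an *$n$-task* is a function into $\omega$ whose domain is a subset of $\{1,\dots,n\}$ containing no two consecutive numbers. Assign to the even numbers $k$ triples $(n_k,\ell_k,F_k)$, where $F_k$ maps $2^{\ell_k}$ to the set of $n_k$-tasks. Do this so that every such triple occurs infinitely often. Fix distinct $r_\xi\in2^\omega$ for the ordinals $\xi<2^\omega$, and put
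$$s_\xi(k)=F_k(r_\xi{\restriction}\ell_k).$$
Given finitely many distinct $\xi$ and an $n$-task for each, there are infinitely many $k$ with $n_k=n$ at which all the $s_\xi(k)$ are the prescribed tasks.

Put $m_k=4n_k$ for even $k$ and $m_k=k+1$ for odd $k$. From now on
$$X=\prod_{k<\omega}\{0,\dots,m_k-1\},$$
with the product of the uniform measures. Write $[k,j]=\{x\in X:x(k)=j\}$.

Let $Y$ be a standard non-atomic probability space, and let $h=(h_l)_{l<\omega}$ be a sequence of free measure-preserving involutions of $Y$. Call an isomorphism $\sigma:X\to Y$ *$\xi$-adapted to $h$* if
$$\sigma^{-1}h_l\sigma\ \text{ maps }[k,j-1]\text{ onto }[k,j]$$
whenever $k$ is even and $s_\xi(k)(j)=l$.

**3.2. Lemma.** *Let $h_1,\dots,h_r$ be free measure-preserving involutions of $Y$, let $m\ge4r$, and let $\mathcal P$ be a finite partition of $Y$. There are sets $E_1,\dots,E_r$ such that the $2r$ sets $E_i$, $h_iE_i$ are pairwise disjoint and each occupies exactly the fraction $1/m$ of every piece of $\mathcal P$.*

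*Proof.* We use induction on $r$, the case $r=0$ being empty. Choose $F$ with $Y=F\sqcup h_rF$. Let $\mathcal P^*$ be the common refinement of $\mathcal P$, $h_r\mathcal P$ and $\{F,h_rF\}$. Then $h_r$ interchanges the pieces of $\mathcal P^*$ in pairs.

Apply the induction hypothesis to $h_1,\dots,h_{r-1}$ and $\mathcal P^*$, and let $W$ be the union of the resulting $2(r-1)$ sets. Both $W$ and $h_rW$ occupy the fraction $2(r-1)/m$ of each piece of $\mathcal P^*$. So for each pair of pieces $\{a,h_ra\}$ we can choose disjoint sets $U_a,V_a\subseteq a\setminus(W\cup h_rW)$, each occupying $1/m$ of $a$. Let $E_r$ be the union of the sets $U_a\cup h_rV_a$, one for each pair. ∎

**3.3. Theorem.** (a) *For all $\xi$, $Y$ and $h$ there is a $\xi$-adapted isomorphism.*

(b) *Suppose that, for each $\xi$ in some subset of $2^\omega$, a sequence $h^\xi$ and an isomorphism $\sigma_\xi$ which is $\xi$-adapted to $h^\xi$ are given. Let $n\ge1$, and let*
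$$g_j=\sigma_{\xi_j}^{-1}h^{\xi_j}_{l_j}\sigma_{\xi_j}\qquad(1\le j\le n)$$
*with $\xi_j\ne\xi_{j+1}$ for $j<n$. Then $g_n\cdots g_1$ is free.*

*Proof.* (a) List a countable dense subset of the measure algebra of $Y$ as $(Z_k)_{k\text{ odd}}$, with infinite repetitions. We choose partitions $\{E_{k,j}:j<m_k\}$ recursively. Each $E_{k,j}$ will occupy the fraction $1/m_k$ of every piece of the common refinement $\mathcal P_k$ of the earlier partitions.

If $k$ is even, the pairs $\{j-1,j\}$ for $j\in\mathrm{dom}\,s_\xi(k)$ are disjoint. Lemma 3.2 gives the corresponding sets, with $h_lE_{k,j-1}=E_{k,j}$ for $l=s_\xi(k)(j)$. Divide the rest of each piece equally among the remaining indices.

If $k$ is odd, divide each piece into $m_k$ equal parts, at most one of which intersects both $Z_k$ and its complement. Then $Z_k$ is within $1/m_k$ of a union of pieces of $\mathcal P_{k+1}$.

The partitions are independent and generate the measure algebra. Hence $[k,j]\mapsto E_{k,j}$ is induced by an isomorphism, which is $\xi$-adapted.

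(b) For each $\xi$ among the $\xi_j$, the set $\{(j,l_j):\xi_j=\xi\}$ is an $n$-task. There are infinitely many $k$ with $n_k=n$ at which all the $s_\xi(k)$ are these tasks. For each such $k$, the product $g_n\cdots g_1$ maps $[k,0]$ onto $[k,n]$, so it moves almost every point of $[k,0]$. These sets $[k,0]$ are independent and have measure $1/(4n)$. They therefore cover almost all of $X$. ∎

## §4. HNN extensions

**4.1.** Let $A=L^\infty(X)$ and $B=L^\infty(Y)$ be subalgebras of $Q$, and let $\sigma:X\to Y$ be an isomorphism. Let $t$ be a unitary in a larger tracial algebra with $bt=t(b\circ\sigma)$ for $b\in B$. Thus $tAt^*=B$. A *reduced word* is a product
$$w=x_0t^{\varepsilon_1}x_1\cdots t^{\varepsilon_n}x_n\qquad(n\ge1,\ x_i\in Q,\ \varepsilon_i=\pm1)$$
in which $x_i\perp A$ whenever $(\varepsilon_i,\varepsilon_{i+1})=(1,-1)$, and $x_i\perp B$ whenever $(\varepsilon_i,\varepsilon_{i+1})=(-1,1)$. Together with $Q$, the reduced words span a dense $*$-subalgebra of the algebra $Q[t]$ generated by $Q$ and $t$.

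We call $t$ a *stable letter over $Q$* if all reduced words have trace $0$. They are then orthogonal to $Q$. For any $Q$ and $\sigma$, a stable letter exists in some tracial extension of $Q$ [23, 7].

The property passes to subalgebras of $Q$ containing $A$ and $B$. By Kaplansky's density theorem, it also passes from the members of an increasing chain to the algebra they generate.

**4.2. Lemma.** *Let $t$ be a stable letter over $Q$, and suppose that $A,B,C$ are separable masas of $Q$. Let $f$ be a partial map of the space of $C$ into itself, and form $H_f$ in $L^2(Q[t])$. If $H_f\not\subseteq L^2(Q)$, then $f$ meets a composition*
$$g_0\sigma^{\varepsilon_1}g_1\cdots\sigma^{\varepsilon_n}g_n\qquad(n\ge1)\tag{2}$$
*of the following kind. Each $g_i$ is a link in $Q$ from $R_i$ to $L_i$, where $L_0=R_n=C$ and*
$$(R_{i-1},L_i)=\begin{cases}(B,A)&\text{if }\varepsilon_i=1,\\ (A,B)&\text{if }\varepsilon_i=-1.\end{cases}$$
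*Moreover, $g_i$ is free if $0<i<n$ and $\varepsilon_i\ne\varepsilon_{i+1}$.*

*Proof.* Since $H_f$ is invariant under $E_Q$, some reduced word $w=x_0t^{\varepsilon_1}\cdots t^{\varepsilon_n}x_n$ is not orthogonal to $H_f$. Define $\Phi_i:L_i\to R_i$ by $\Phi_i(a)=E_{R_i}(x_i^*ax_i)$.

For $c\in C$, write $x_0^*cx_0=\Phi_0(c)+y$ with $y\perp R_0$. The contribution of $y$ to $w^*cw$ is a reduced word, which $E_C$ annihilates. The contribution of $\Phi_0(c)$ is $w_1^*(\Phi_0(c)\circ\sigma^{\varepsilon_1})w_1$, where $w_1=x_1t^{\varepsilon_2}\cdots x_n$. Repeating the argument, we see that $c\mapsto E_C(w^*cw)$ is the composition of the maps $\Phi_i$ and $b\mapsto b\circ\sigma^{\varepsilon_i}$. So $\kappa_w$ is the corresponding composition of the kernels $\kappa_{x_i}$ and the maps $\sigma^{\varepsilon_i}$.

Consider two kernels $\kappa',\kappa''$ whose atoms are given almost everywhere by countable sets $\mathcal F',\mathcal F''$ of injective measure-preserving partial maps. We claim that the atoms of
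$$\kappa(y)=\int\kappa''(y')\,d\kappa'(y)(y')$$
are given by the compositions $g''g'$. Indeed, for almost all $y$, the measure $\kappa'(y)$ vanishes on the exceptional null set of $\kappa''$. If $z$ is an atom of $\kappa(y)$, then $\kappa'(y)$ gives positive mass to the countable set $\{(g'')^{-1}(z):g''\in\mathcal F''\}$. So one of the points of this set is an atom $g'(y)$ of $\kappa'(y)$, as claimed.

By 2.2(b) and this claim, the atoms of $\kappa_w$ are given by countably many compositions (2). The freeness condition holds because $w$ is reduced. By (1), $f(y)$ is an atom of $\kappa_w(y)$ for a non-null set of $y$. ∎

**4.3. Corollary.** *Let $Q,t,A,B,C$ be as in 4.2.*

(a) *If $C$ is linked in $Q$ neither to $A$ nor to $B$, then $H_f\subseteq L^2(Q)$ for all $f$.*

(b) *If $A$ is a masa of $Q[t]$, then so is $C$.*

*Proof.* (a) In this case there is no link $g_0$ as in (2).

(b) Let $x\in C'\cap Q[t]$. Both $A$ and $B=tAt^*$ are masas of $Q[t]$. Hence, if $r\in C$ is the range projection of a link in $Q$ from $A$ or $B$, then $Cr$ is maximal abelian in $rQ[t]r$, and $xr\in C$.

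Let $1-p$ be the supremum of these projections $r$, and let $f$ be the identity on the support of $p$. This $f$ meets no composition (2), since the range of $g_0$ lies under $1-p$. So $xp\in H_f\subseteq L^2(Q)$, and $xp\in C'\cap Q=C$. Thus $x\in C$. ∎

**4.4. Lemma.** *Let $t$ be a stable letter over $Q$. Let $s$ be a stable letter over $Q[t]$ for an isomorphism between two subalgebras of $Q$. Then $t$ is a stable letter over $Q[s]$.*

*Proof.* Consider words $x_0u_1x_1\cdots u_nx_n$ with $n\ge 1$, $x_i\in Q$ and $u_i\in\{t^{\pm1},s^{\pm1}\}$. Call such a word reduced if $x_i$ satisfies the orthogonality condition of 4.1 for the relevant letter whenever $u_{i+1}=u_i^{-1}$.

Every such reduced word has trace $0$. This is clear if $s^{\pm1}$ does not occur. Otherwise it is a reduced word in $s$ over $Q[t]$, because reduced words in $t$ are orthogonal to $Q$.

Now take a reduced word in $t$ whose coefficients lie in the span of $Q$ and the reduced words in $s$ over $Q$. Expanding the coefficients writes it as a sum of reduced words in both letters, so it has trace $0$. Kaplansky's density theorem extends this to coefficients in $Q[s]$. ∎

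## §5. A factor whose masas are all conjugate

**5.1. The construction.** Let $N$ be a separable II₁ factor. By (I)(i), choose a semi-regular masa $A\subseteq N$; its normalizer acts ergodically on it. Let $h^0$ be a sequence of involutions given by 2.3(b) for $A\subseteq N$. Identify $A$ with $L^\infty(X)$ by a $0$-adapted isomorphism, so that $\sigma_0=\mathrm{id}$. Let $\mathcal G_0$ be the set of self-links of $A$ in $N$.

We construct an increasing chain of algebras $M_\delta$ for $1\le\delta\le2^\omega$, starting with $M_1=N$. At limits we take the algebra generated by the earlier ones. A stage $\xi\ge1$ is either *passive*, in which case $M_{\xi+1}=M_\xi$ and $\mathcal G_\xi=\emptyset$, or *active*.

For $S\subseteq\delta$, let $M_S$ be generated by $N$ and the unitaries $t_\xi$ added at active stages $\xi\in S$. Call $S$ *closed* if $S_\xi\subseteq S$ for all active $\xi\in S$. Here $S_\xi$ is part of the data of an active stage, which are the following:

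- a separable masa $B_\xi=L^\infty(Y_\xi)$ of $M_\xi$ which is not linked to $A$ in $M_\xi$;
- a countable closed set $S_\xi\subseteq\xi$ with $B_\xi\subseteq M_{S_\xi}$;
- a sequence $h^\xi$ of free measure-preserving involutions of $Y_\xi$, such that every free self-link of $B_\xi$ in $M_\xi$ meets one of them;
- an isomorphism $\sigma_\xi:X\to Y_\xi$ which is $\xi$-adapted to $h^\xi$;
- a stable letter $t_\xi$ over $M_\xi$ for $\sigma_\xi$.

We then put $M_{\xi+1}=M_\xi[t_\xi]$ and
$$\mathcal G_\xi=\{\sigma_\xi^{-1}g\sigma_\xi:\ g\text{ is a self-link of }B_\xi\text{ in }M_\xi\}.$$

Each element of $M_\delta$ lies in an algebra generated by $N$ and countably many $t_\xi$. So every separable subalgebra of $M_\delta$ lies in $M_S$ for some countable closed $S$.

A product $g_1\cdots g_n$ with $n\ge 1$ is *alternating* if $g_i$ is a free member of $\mathcal G_{\xi_i}$ and $\xi_i\ne\xi_{i+1}$. We have:
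$$\text{every alternating product is free.}\tag{3}$$
Otherwise we could shrink its non-null set of fixed points $n$ times, until each factor agreed with one of the chosen involutions. This would contradict 3.3(b).

We shall maintain two conditions.

$(\mathrm a_\delta)$ $A$ is a masa of $M_\delta$.

$(\mathrm b_\delta)$ Every self-link of $A$ in $M_\delta$ meets a product of members of $\bigcup_{\xi<\delta}\mathcal G_\xi$.

By $(\mathrm a_\delta)$ and ergodicity, $M_\delta$ is a II₁ factor.

In $(\mathrm b_\delta)$ the product can be taken to be the identity or alternating. To see this, choose a shortest product which the link meets, allowing the empty product. Restrict its factors to the set of agreement and its successive images. Adjacent factors from the same $\mathcal G_\xi$ could be merged. A factor which is not free could be deleted after a further restriction. So neither case occurs.

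**5.2. Lemma.** *Suppose that the construction has been carried out below $\delta$ and that $(\mathrm a_\delta)$ holds. Let $S\subseteq\delta$ be countable and closed, and let $C$ be a masa of $M_S$. Then $C$ is a masa of $M_\delta$. If $C$ is not linked to $A$ in $M_\delta$, then every self-link of $C$ in $M_\delta$ is a link in $M_S$.*

*Proof.* We first show that the stable letters may be reordered.

*Claim.* If $T\subseteq\delta$ is closed, $\xi\in\delta\setminus T$ is active and $S_\xi\subseteq T$, then $t_\xi$ is a stable letter over $M_T$.

We prove by induction on $\eta\in[\xi,\delta]$ that $t_\xi$ is a stable letter over $M_{T\cap\eta}$. For $\eta=\xi$ this holds because $B_\xi\subseteq M_{T\cap\xi}\subseteq M_\xi$. Limit steps are covered by 4.1. At a successor step there is something to prove only if $\eta\in T$ is active. Then $\eta>\xi$, and $Q=M_{T\cap\eta}$ contains $A$, $B_\xi$ and $B_\eta$. Moreover, $t_\eta$ is a stable letter over $Q[t_\xi]\subseteq M_\eta$. By 4.4, $t_\xi$ is a stable letter over $Q[t_\eta]$. This proves the Claim.

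Put $Q_\xi=M_{S\cup\xi}$ for $1\le\xi\le\delta$. This is a continuous chain from $M_S$ to $M_\delta$. By the Claim, each proper step is an extension $Q_\xi[t_\xi]$ by a stable letter.

The algebras $A$ and $B_\xi=t_\xi At_\xi^*$ are masas of $M_\delta$, hence of every subalgebra containing them. By 4.3(b) and 2.3(a), $C$ is a masa of each $Q_\xi$.

If $C$ is not linked to $A$ in $M_\delta$, it is not linked to any $B_\xi$ either. Fix a partial map $f$. By induction on $\xi$ we get
$$H_f\cap L^2(Q_\xi)\subseteq L^2(M_S),$$
using 4.3(a) at successor steps and conditional expectations at limits. In particular, a partial isometry implementing a self-link of $C$ lies in $M_S$. ∎

**5.3. Lemma.** *Assume $(\mathrm a_\xi)$ and $(\mathrm b_\xi)$. Let $B$ be a separable masa of $M_\xi$ which is not linked to $A$ in $M_\xi$. Then stage $\xi$ can be made active with $B_\xi=B$, and $(\mathrm a_{\xi+1})$ and $(\mathrm b_{\xi+1})$ hold.*

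*Proof.* Choose a countable closed $S_\xi\subseteq\xi$ with $B\subseteq M_{S_\xi}$. By 5.2, all self-links of $B$ in $M_\xi$ are links in the separable algebra $M_{S_\xi}$. So 2.3(b) gives $h^\xi$. Then 3.3(a) gives $\sigma=\sigma_\xi$, and 4.1 gives $t_\xi$.

Apply 4.2 with $Q=M_\xi$ and $C=A$. There are no links between $A$ and $B$ in $M_\xi$, so $L_i=R_i$ for all $i$ in (2). Therefore $n$ is even, the signs are $-1,1,\dots,-1,1$, and (2) takes the form
$$g_0\,(\sigma^{-1}g_1\sigma)\,g_2\,(\sigma^{-1}g_3\sigma)\cdots(\sigma^{-1}g_{n-1}\sigma)\,g_n.\tag{4}$$
The bracketed factors are free members of $\mathcal G_\xi$. The others are self-links of $A$ in $M_\xi$, and they are free except possibly for $g_0$ and $g_n$.

Start with any non-null part of the domain of (4). After shrinking it, $(\mathrm b_\xi)$ lets us replace each $g_{2i}$ by an alternating product of members of $\bigcup_{\eta<\xi}\mathcal G_\eta$, or by the identity. The second case can occur only for $g_0$ and $g_n$. So every non-null restriction of (4) meets an alternating product.

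By (3), the identity meets no composition (4). Hence 4.2 gives $H_{\rm id}\subseteq L^2(M_\xi)$, and $(\mathrm a_{\xi+1})$ follows from $(\mathrm a_\xi)$.

Finally, let $v\in M_{\xi+1}$ implement a self-link $g$ of $A$. If $v\in M_\xi$, use $(\mathrm b_\xi)$. Otherwise $g$ meets a composition (4), and hence an alternating product. This proves $(\mathrm b_{\xi+1})$. ∎

**5.4. Proof of Theorem A.** Conditions $(\mathrm a_1)$ and $(\mathrm b_1)$ are clear, and both conditions pass to limits by 2.3(a). Every $M_\delta$ has density at most $2^\omega$, so it has cardinality $2^\omega$.

By bookkeeping, consider each self-adjoint element of each $M_\eta$, $\eta<2^\omega$, at some stage $\xi\ge\eta$. If the element considered at stage $\xi$ generates a masa of $M_\xi$ not linked to $A$ in $M_\xi$, treat this masa by 5.3. Otherwise let the stage be passive.

Let $M$ be the final algebra. It is a II₁ factor of cardinality $2^\omega$, and it is the union of the earlier algebras. Lemma 5.2 with $S=\emptyset$ gives assertion 3.

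*Every masa $C$ of $M$ is separable.* We choose an increasing sequence of countable closed sets $T_i$. Given $T_i$, fix a countable dense subset of $M_{T_i}$. For each $x$ in it, $E_C(x)$ is a limit of convex combinations of elements $uxu^*$, involving countably many unitaries $u\in C$. Choose $T_{i+1}$ so that all these unitaries lie in $M_{T_{i+1}}$.

Let $S=\bigcup_iT_i$, and suppose that $y\in M_S$ commutes with $C\cap M_S$. For each chosen $x$, averaging gives $\|y-E_C(x)\|_2\le\|y-x\|_2$. The chosen $x$ are dense in $M_S$, so $y\in C$. Thus $C\cap M_S$ is a masa of $M_S$. By 5.2 it is a masa of $M$, so it equals $C$.

*Every masa $C$ of $M$ is linked to $A$.* A self-adjoint generator of $C$ was considered at some stage $\xi$, and $C$ is a masa of $M_\xi$. Either it was already linked to $A$ in $M_\xi$, or it became linked to $A$ through $t_\xi$.

*Every non-zero projection $p\in C$ dominates the range of a link from $A$.* Choose a projection $q\le p$ in $C$ with $\tau(q)=1/n$ for some $n$. Choose matrix units $e_{ij}\in M$ with $e_{11}=q$ and $\sum_ie_{ii}=1$. The masa $\bigoplus_ie_{i1}Ce_{1i}$ is linked to $A$. Restrict a link to one summand and compose it with $e_{1i}$.

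*Every masa $C$ of $M$ is conjugate to $A$.* Take a maximal family of partial isometries implementing links from $A$ to $C$, with orthogonal initial projections and orthogonal final projections. Let $v$ be their sum.

If $v$ is not unitary, then both $1-v^*v$ and $1-vv^*$ are non-zero. There is a link from $A$ with range under $1-vv^*$. By ergodicity, some self-link of $A$ carries a part of $1-v^*v$ into the domain of this link. Their composition contradicts maximality. So $v$ is unitary, and $vAv^*=C$. This proves assertion 1.

The masa $A$ is semi-regular and not singular in $M$, because its normalizer acts ergodically on it. By conjugacy the same holds for all masas.

Finally, take a singular masa $C$ of $N$, using (I)(ii), and a non-zero $x\in N$ with $x\perp C$. If $C$ were Cartan in $M$, then $x$ would be non-orthogonal to some unitary normalizing $C$. By (1) and 2.2(b), applied in $N$, there would be a free self-link of $C$ in $N$. Restrict it so that its domain and range are disjoint, and let $v\in N$ implement the restriction. Then
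$$v+v^*+(1-v^*v-vv^*)$$
is a unitary in $N\setminus C$ normalizing $C$, a contradiction. So $C$ is not Cartan in $M$, and by conjugacy no masa is. ∎

## §6. Generic masas

**6.1.** In this section $M$ is an arbitrary II₁ factor, and $\mathcal D$ is a dense subset of its unit ball. For a projection $p$, put $x_p=px(1-p)$. The letter $P$ denotes a finite-dimensional abelian subalgebra. Thus $E_{P'\cap M}(x)=\sum_ffxf$, summed over the minimal projections $f$ of $P$.

**Lemma.** *Let $A$ be generated by a commuting set $\mathcal E$ of projections, and put $C=A'\cap M$. Assume that*

(a) *the elements $E_C(x)$, $x\in\mathcal D$, lie in one abelian subalgebra;*

(b) *for all $x\in\mathcal D$, $p\in\mathcal E$ and $\varepsilon>0$ there is a unitary $u\in A$ with $\|E_C(x_p^*ux_p)\|_2<\varepsilon$.*

*Then $C$ is a singular masa.*

*Proof.* By (a), $C$ is abelian. Since $C'\cap M\subseteq A'\cap M=C$, it is a masa.

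Suppose that a unitary $v\notin C$ normalizes $C$. Then $v$ fails to commute with some $p\in\mathcal E$. As $p$ and $v^*pv$ have the same trace, $v_p\ne0$. For each unitary $u\in A$, the element $v_p^*uv_p$ lies in $C$ and has $\|\cdot\|_2$-norm $\|v_p\|_2$. Hence
$$\|E_C(x_p^*ux_p)\|_2\ge\|v_p\|_2-2\|x-v\|_2\qquad(x\in\mathcal D).$$
For $x$ close to $v$ this contradicts (b). ∎

**6.2.** The next lemma is a form of Popa's local quantization [13, 16]. We include a proof, since $N$ need not be a factor.

**Lemma.** *Let $N\subseteq M$ be a subalgebra of type II₁, and put $Z=N'\cap M$. For $y\in M$ and $\varepsilon>0$ there is $P\subseteq N$ with $\|E_{P'\cap M}(y)-E_Z(y)\|_2<\varepsilon$.*

*Proof.* We may assume $E_Z(y)=0$. Call $K\subseteq N$ *good* if $K=K_0\vee F$, where $K_0$ is a unital full matrix algebra of size a power of $2$, and $F$ is a finite-dimensional subalgebra of the centre of $N$.

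Every unitary of $N$ is a $\|\cdot\|_2$-limit of unitaries from good subalgebras. Indeed, first approximate it by a unitary with finite spectrum. Then approximate the centre-valued traces of the spectral projections by dyadic step functions.

Write $y_K=E_{K'\cap M}(y)$, and suppose $y_K\ne0$. The algebra $N_1=K_0'\cap N$ is of type II₁ and has the same centre as $N$. Since $y_K$ commutes with $K_0$, we have $E_{N_1'\cap M}(y_K)=E_Z(y_K)=0$. So some unitary $u$ in a good subalgebra $L$ of $N_1$ satisfies
$$\mathrm{Re}\langle uy_Ku^*,y_K\rangle<\tfrac12\|y_K\|_2^2.$$
The algebra $K\vee L$ is good, and
$$\|y_{K\vee L}\|_2^2\le\|\tfrac12(y_K+uy_Ku^*)\|_2^2\le\tfrac34\|y_K\|_2^2.$$
Thus we can make $\|y_K\|_2$ as small as we wish. We can also make the size $n$ of $K_0$ as large as we wish.

Let $D$ be the diagonal of $K_0$, and put $P_k=kDk^*\vee F$ for unitaries $k\in K_0$. By Schur's lemma, the Haar average of the projections $E_{kDk^*}$ acts on the traceless matrices as the scalar $(n-1)/(n^2-1)=1/(n+1)$. Using $L^2(M)=L^2(K_0)\otimes L^2(K_0'\cap M)$, we get
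$$\int\|E_{P_k'\cap M}(y)\|_2^2\,dk\le\|y_K\|_2^2+\frac{\|y\|_2^2}{n+1}.$$
So some $P_k$ is as required. ∎

**6.3. Lemma.** *Let $N\subseteq M$ be of type II₁, with $Z=N'\cap M$ abelian. Let $p$ be a central projection of $N$, let $\|x\|\le1$, and let $\varepsilon>0$. There are $P\subseteq N$ and a self-adjoint unitary $u\in P$ with $\|E_{P'\cap M}(x_p^*ux_p)\|_2<\varepsilon$.*

*Proof.* Take a unital matrix algebra $K\subseteq N$ of size $n=2^r$. The tensor products of Pauli matrices form an orthonormal basis $u_1,\dots,u_{n^2}$ of $K$ consisting of self-adjoint unitaries. Positive elements $k\in K$ satisfy $\tau(k^2)\le n\tau(k)^2$. Hence, for every projection $f\in M$,
$$\sum_j|\tau(fx_p^*u_jx_p)|^2=\|E_K(x_pfx_p^*)\|_2^2\le n\,\tau(f)^2.$$
Divide by $\tau(f)$, sum over a finite partition of unity in $Z$, and pass to the limit over such partitions. This gives
$$\sum_j\|E_Z(x_p^*u_jx_p)\|_2^2\le n.$$
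So if $n$ is large, some $y=x_p^*u_jx_p$ has $\|E_Z(y)\|_2<\varepsilon/2$. By 6.2 there is $P_0\subseteq N$ with $\|E_{P_0'\cap M}(y)\|_2<\varepsilon$.

Put $u=pu_j+(1-p)$, and let $P$ be generated by $p$, $u$ and $(1-p)P_0$. This algebra is abelian. We have $x_p^*ux_p=y=(1-p)y(1-p)$, so $E_{P'\cap M}(y)=E_{P_0'\cap M}(y)$. ∎

**6.4. Proposition.** *Suppose that $M$ has density less than $\mathrm{cov}(\mathcal M)$ and contains a separable II₁ subfactor $N$ with $Z=N'\cap M$ abelian. Then $M$ has a singular masa.*

*Proof.* Take $|\mathcal D|<\mathrm{cov}(\mathcal M)$. The sequences $(p_i)_{i<\omega}$ of commuting projections in $N$ form a Polish space in the product of the $\|\cdot\|_2$-topologies. Let $P_n$ be generated by $p_0,\dots,p_{n-1}$. For $x\in\mathcal D$, $i<\omega$ and rational $\varepsilon>0$, consider two requirements.

- For some $n$, the element $E_{P_n'\cap M}(x)$ has distance less than $\varepsilon$ from $P_n\vee Z$.
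- For some $n>i$ and some self-adjoint unitary $u\in P_n$, we have $\|E_{P_n'\cap M}(x_{p_i}^*ux_{p_i})\|_2<\varepsilon$.

Each requirement defines an open set. Indeed, the $2^n$ products of the projections $p_j$ and $1-p_j$ depend continuously on the sequence, and the witnesses are combinations of these products with fixed coefficients in $Z$.

Each of these sets is also dense. Given $p_0,\dots,p_{m-1}$ with $m>i$, the algebra $P_m'\cap N$ is of type II₁. Its relative commutant in $M$ is the abelian algebra $P_m\vee Z$, and $p_i$ is central in it. Apply 6.2 or 6.3 to this algebra, and continue the sequence with generators of the resulting $P$, followed by zeros.

Choose a sequence meeting all requirements. Let $A$ be the algebra it generates, and put $C=A'\cap M$. Since $E_C=E_C\circ E_{P_n'\cap M}$, the first requirements put every $E_C(x)$ in the abelian algebra $A\vee Z$. The second requirements give 6.1(b). So $C$ is a singular masa. ∎

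**6.5. Proof of Theorem B.** Let $M$ have density $\omega_1$, and take $|\mathcal D|=\omega_1$.

*Case 1: for some separable abelian $B\subseteq M$, the algebra $B'\cap M$ has a non-zero abelian projection $q$.* Then $(Bq)'\cap qMq$ is abelian, so it is a masa of $qMq$. Shrinking $q$ inside this masa, we may assume $\tau(q)=1/n$.

Choose matrix units $e_{ij}$ with $e_{11}=q$ and $\sum_ie_{ii}=1$. Together with $Bq$ they generate a separable algebra. Its relative commutant in $M$ is isomorphic to $(Bq)'\cap qMq$, and so is abelian. Enlarge the algebra to a separable II₁ subfactor and apply 6.4.

*Case 2: $B'\cap M$ is of type II₁ for every separable abelian $B\subseteq M$.* We build an increasing continuous chain of countable commuting sets of projections $\mathcal E_\alpha$, $\alpha<\omega_1$, starting with $\{1\}$. By bookkeeping, every triple $(x,p,\varepsilon)$ with $x\in\mathcal D$, $p\in\bigcup_\alpha\mathcal E_\alpha$ and $\varepsilon>0$ rational is treated at some stage $\alpha$ with $p\in\mathcal E_\alpha$.

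At that stage let $N=\mathcal E_\alpha'\cap M$. It is of type II₁, and $N'\cap M$ is its centre, which contains $p$. By 6.2 there are $P\subseteq N$ and a central element $z\in N$ with $\|E_{P'\cap M}(x)-z\|_2<\varepsilon$. Add to $\mathcal E_\alpha$ countably many commuting projections which generate $P$ and $z$. Then apply 6.3 to the relative commutant of the enlarged set, and add the projections of the algebra it provides. This defines $\mathcal E_{\alpha+1}$.

Let $A$ be generated by all the $\mathcal E_\alpha$, and put $C=A'\cap M$. Then $E_C(x)\in A$ for all $x\in\mathcal D$, and 6.1(b) holds. So $C$ is a singular masa. ∎

**6.6. Proof of the Corollary.** Under CH, the factor of Theorem A has density at most $\omega_1$. It is not separable, by (I)(ii). So both statements fail under CH.

After adding $\omega_2$ Cohen reals, Theorem B gives a singular masa in every II₁ factor of density $\omega_1$. Every II₁ factor also has a non-singular masa: write it as $M_2(\mathbb C)\otimes Q$, and tensor the diagonal with a masa of $Q$. So both statements hold in this model. ∎

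## §7. Generalizations

**7.1.** If $M$ is as in Theorem A, then all masas are conjugate in every amplification $M^s$, $0<s<\infty$.

For a corner $pMp$, extend two of its masas to masas of $M$ and conjugate them onto $A$. They become corners $Ap_1$ and $Ap_2$ of equal trace. These corners are conjugate, by ergodicity and the exhaustion argument of 5.4.

For $M_n(M)$, any masa contains $n$ orthogonal projections of trace $1/n$. After a conjugation it is therefore a direct sum of $n$ masas of $M$, and these can be conjugated separately. The first argument applies to $M_n(M)$ as well, and every amplification is a corner of some $M_n(M)$.

**7.2.** Proposition 6.4 covers every factor of density less than $\mathrm{cov}(\mathcal M)$ which has a separable masa. Theorem B removes the assumption on masas only at density $\omega_1$.

**Question 3.** *Does every II₁ factor of density less than $\mathrm{cov}(\mathcal M)$ have a singular masa?*

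The construction in §5 depends on free extensions, so it leaves the amenable case open.

**Question 4.** *Does every injective II₁ factor have a singular masa?*
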